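\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\inp}[2]{\langle #1, #2 \rangle}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Bessel sequences and the distance to the cube]{Bessel sequences, the distance to the cube and bounded orthonormal bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Feichtinger conjecture and restricted invertibility supply Riesz basic sequences, but not bases. We treat two old problems in which a basis of the whole space is required. First, we prove that every $n$-dimensional normed space lies within Banach--Mazur distance $2n^{2/3}$ of $\ell_\infty^n$, and that this is sharp up to a factor of order $\log^2n$. This determines the exponent in Pe\l czy\'nski's problem. Second, we prove that for every Bessel sequence of unit vectors in dimension $n$ there is an orthonormal basis in which all of its coordinates are $O(n^{-1/2})$. Applied to kernel functions, this gives uniformly bounded orthonormal bases of homogeneous polynomials in any number of complex variables, and of holomorphic sections of the powers of any positive line bundle.
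\end{abstract}
\maketitle

\section{Introduction}

This paper is about passing from Riesz basic sequences to bases. The Feichtinger conjecture says that a Bessel sequence of unit vectors is a finite union of Riesz basic sequences. Lata and Paulsen \cite{LP} showed that the case of normalized kernel functions is equivalent to the whole conjecture, and Marcus, Spielman and Srivastava \cite{MSS} proved it.

In dimension $n$, selection theorems of this kind can produce $(1-\epsilon)n$ well-conditioned vectors, with constants that degenerate as $\epsilon\to0$. The last $\epsilon n$ dimensions have been the obstacle in both of the following problems.

\begin{prob}[Pe\l czy\'nski \cite{Pe}]\label{p1}
How large can the Banach--Mazur distance from an $n$-dimensional normed space to $\ell_\infty^n$ be?
\end{prob}

\begin{prob}[see \cite{Bo1,Bo2,Sh}]\label{p2}
Does the Hardy space of the ball of $\bb C^\nu$ have a uniformly bounded orthonormal basis of homogeneous polynomials? Do the holomorphic sections of the powers of a positive line bundle have uniformly bounded orthonormal bases?
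\end{prob}

We answer the first up to a logarithmic factor and the second in full. The statements need some notation.

Hilbert space norms are written $|\cdot|$, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. Unless we say otherwise, $c$ and $C$ are positive absolute constants that may change from line to line. A sequence $\{f_i\}$ has {\bf Bessel bound} $B$ if $\sum_i|\inp{x}{f_i}|^2\le B|x|^2$ for all $x$. In a reproducing kernel Hilbert space, $k_x$ is the {\bf kernel function} at $x$ and $\widetilde k_x=k_x/|k_x|$. The {\bf Banach--Mazur distance} $d(E,F)$ is the infimum of $\|T\|\,\|T^{-1}\|$ over isomorphisms $T:E\to F$. Note that $d(E,\ell_1^n)=d(E^*,\ell_\infty^n)$.

\begin{thm}\label{cube}
\begin{itemize}
\item[(i)] Let $E$ be a real or complex normed space of dimension $n$. Its unit ball contains a basis $b_1,\dots,b_n$ such that
$$\Big(\sum_j|a_j|^2\Big)^{1/2}\le 2n^{1/6}\Big\|\sum_ja_jb_j\Big\|_E$$
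for all scalars $a_j$. Consequently
$$d(E,\ell_1^n)\le 2n^{2/3}\quad\text{and}\quad d(E,\ell_\infty^n)\le 2n^{2/3}.$$
\item[(ii)] For every $n\ge2$ there is a real normed space $E$ of dimension $n$ with
$$d(E,\ell_1^n)=d(E^*,\ell_\infty^n)\ge \frac{c\,n^{2/3}}{\log^2n}.$$
\end{itemize}
\end{thm}

The second theorem has the hypothesis of the Feichtinger conjecture, except that the norms need not be bounded below.

\begin{thm}\label{flat}
Let $\cl H$ be a real or complex Hilbert space of dimension $n$. Let $\{f_i\}\subseteq\cl H$ have Bessel bound $B\ge1$, with $|f_i|\le1$ for all $i$. Then $\cl H$ has an orthonormal basis $w_1,\dots,w_n$ such that
$$|\inp{w_l}{f_i}|\le C\sqrt{\frac{\log 2B}{n}}\qquad\text{for all } l,i.$$
\end{thm}

The dependence on $B$ is optimal. In Section \ref{cons} we apply this theorem to kernel functions and answer both parts of Problem \ref{p2} affirmatively.

\section{History}

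The Feichtinger conjecture is a partition form of the restricted invertibility theorem of Bourgain and Tzafriri \cite{BT}; see \cite{CCLV}. Selection results of that type have also driven the upper bounds in Problem \ref{p1}. John's theorem gives $d(E,\ell_\infty^n)\le n$. Bourgain and Szarek \cite{BS} obtained $o(n)$, and Szarek and Talagrand \cite{ST} obtained $Cn^{7/8}$. The best earlier exponent known to us dates from 1995.

\begin{thm}[Giannopoulos \cite{Gi}]
Every real $n$-dimensional normed space $E$ satisfies $d(E,\ell_\infty^n)\le Cn^{5/6}$.
\end{thm}

Youssef \cite{Yo} later derived the bound $(2n)^{5/6}$ from restricted invertibility. Lower bounds come from the random polytopes of Gluskin \cite{Gl}. Szarek \cite{Sz1} obtained $c\sqrt n\log n$, and Tikhomirov \cite{Ti} obtained $n^{5/9}$ up to logarithms. Preprints of 2026, by Friedland among others, raise the lower exponent further. We know that work only from recollection, in which the exponent $2/3$ also figures. We use nothing from it, but it may overlap with part (ii) of Theorem \ref{cube}.

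Our proof of (i) maximizes a determinant which mixes the extremal problem of Auerbach and Fekete with that of John and of Kiefer and Wolfowitz \cite{KW}. The exchange inequality in it is standard in optimal design; see \cite{MSTX}. For (ii) we use Gluskin polytopes and, as in \cite{Sz1,Ti}, a union bound over matrices of low complexity. We reach such matrices by Maurey's empirical method, applied repeatedly and in a way that controls the inverse.

For Problem \ref{p2}, Ryll and Wojtaszczyk \cite{RW} found one bounded polynomial in each degree. Bourgain constructed bases for $\nu=2$ in 1985 \cite{Bo1} and for $\nu=3$ in 2016 \cite{Bo2}. For line bundles, Shiffman \cite{Sh} obtained a positive proportion of a basis. Marzo and Ortega-Cerd\`a \cite{MO} reached any proportion $1-\epsilon$ by means of Riesz basic sequences of kernel functions. Such sequences exist near the critical density in great generality \cite{BV}, but Riesz bases of kernel functions may fail to exist \cite{OC}. Our proof does not need them. Its last step, mixing by a Haar matrix, is a device of Olevski\u\i; see \cite{OP}.

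\section{Preliminary Results}

We shall use the following estimate of Szarek \cite{Sz2}.

\begin{thm}\label{sz}
Let $G$ be a $p\times p$ matrix of independent standard real Gaussians, and let $1\le j\le p/2$. With probability at least $1-Ce^{-cj^2}$, the $j$ smallest singular values of $G$ are at most $Cj/\sqrt p$.
\end{thm}

Next we record the Haar matrix of arbitrary order.

\begin{prop}\label{haar}
There is a real orthogonal matrix $(h_j(l))_{j,l=1}^n$ with $|h_j(l)|\le2\sqrt{j/n}$ such that, for each integer $s\ge0$, the rows $h_j$ with $2^{s-1}<j\le2^s$ have disjoint supports.
\end{prop}

\begin{proof}
Let $h_1=n^{-1/2}$. Split $\{1,\dots,n\}$ into two parts whose sizes differ by at most one, and continue in the same way until only singletons remain. To each set that is split, attach a unit vector supported on it, of mean zero and constant on each of its two parts. List these vectors by generation. Those of generation $s\ge1$ receive the indices $2^{s-1}<j\le\min(2^s,n)$. Each lives on a set of size $r\ge n/2^s$ and is bounded by $\sqrt{2/r}\le2\sqrt{j/n}$.
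\end{proof}

Let $\cl A$ be the set of real $m\times n$ matrices whose columns have $\ell_1$-norm at most one. We write $N(A)$ for the number of nonzero entries of $A$, and $L=\log n$. The next result makes a matrix sparse while barely enlarging a right inverse.

\begin{prop}\label{round}
Let $n\ge3$, let $V\ne0$ be a finite-dimensional real Hilbert space, and let $u_1,\dots,u_m\in V$ and $\eta>0$. For $A\in\cl A$ define $M_A:\bb R^n\oplus V\to V$ by
$$M_A(b,z)=\sum_i(Ab)_iu_i+\sqrt\eta\,z.$$
Suppose that $M_A$ has a right inverse $P_0$ with $|P_0u_i|^2\le\beta$ for all $i$. Then there are $A'\in\cl A$ and a right inverse $P'$ of $M_{A'}$ such that
$$\|P'\|_{\HS}^2\le(1+3/L)\|P_0\|_{\HS}^2,\qquad N(A')\le CnL(1+\beta L^2).$$
\end{prop}

\begin{proof}
Let $e_j$ be the standard basis of the summand $\bb R^n$, and put $x_j=M_Ae_j$. Fix random vectors $\zeta_j$ with values in $\{0,\pm u_1,\dots,\pm u_m\}$ and $\bb E\zeta_j=x_j$. Set $\delta=1/(L(1+L))$. We replace the columns one at a time, in a uniformly random order.

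Suppose that column $j$ is next, that $M$ is the current operator and that $P$ is its current right inverse. Put $y(v)=\inp{Pv}{e_j}$ and $\beta_j=\bb E|P\zeta_j|^2$, the expectation being over $\zeta_j$ only. The probability measures on $\{0,\pm u_i\}$ under which $y$ has mean $y(x_j)$ form a polytope, and each vertex is supported on at most two points. Write the law of $\zeta_j$ as a mixture of vertices, and let $\theta$ be the barycenter of the random vertex. Then
$$\bb E\theta=x_j,\qquad y(\theta)=y(x_j),\qquad \bb E|P\theta|^2\le\beta_j.$$
Replace $x_j$ by the average $x_j+\xi$ of $t=1+\lfloor\beta_j/\delta\rfloor$ independent copies of $\theta$. The new column of coefficients has $\ell_1$-norm at most one and at most $2t$ nonzero entries. Moreover $\bb E\xi=0$, $y(\xi)=0$ and $\bb E|P\xi|^2\le\delta$.

The new operator $M+\xi e_j^T$ sends $Pv$ to $v+y(v)\xi$, and so it sends $P\xi$ to $\xi$. Hence $P_+v=Pv-y(v)P\xi$ is a right inverse for it, and
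$$\bb E|P_+v|^2\le|Pv|^2+\delta\inp{Pv}{e_j}^2.$$
If $j$ is uniform among $p$ indices, the right side has average at most $(1+\delta/p)|Pv|^2$. Since $\prod_{p\le n}(1+\delta/p)\le e^{1/L}$, the final right inverse satisfies $\bb E|P'v|^2\le e^{1/L}|P_0v|^2$ for every $v$.

Now condition on the time at which a given column $j$ is treated. Each earlier column is then uniform among the untreated columns other than $j$. The same estimate therefore holds up to that time, and $\bb E\beta_j\le e\beta$. Thus $\bb EN(A')\le N_0:=2n(1+e\beta/\delta)$. For some outcome,
$$\frac{\|P'\|_{\HS}^2}{\|P_0\|_{\HS}^2}+\frac{N(A')}{LN_0}\le e^{1/L}+\frac1L\le1+\frac3L,$$
and this outcome has both properties.
\end{proof}

Our last preliminary result gives a random unit vector which is flat against a Bessel sequence and yet neglects no direction.

\begin{prop}\label{gibbs}
Let $\cl H$ be a real or complex Hilbert space of finite dimension $j\ge5000$. Let $\{f_i\}$ be a finite sequence in its unit ball with Bessel bound $B\ge1$. There is a random unit vector $u$ such that
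\begin{itemize}
\item[(i)] $|\inp{u}{f_i}|\le C\sqrt{(\log2B)/j}$ for all $i$, almost surely;
\item[(ii)] $\bb P\big(|\inp uv|^2\ge|v|^2/(16j)\big)\ge1/72$ for every $v\in\cl H$.
\end{itemize}
\end{prop}

\begin{proof}
We work in $\bb R^p$, where $p=j$ or $p=2j$. In the complex case we use both $f_i$ and $\sqrt{-1}f_i$, which together have real Bessel bound $B$. Discard zero vectors.

Let $\lambda\ge2$ and $\psi(s)=s^3/(1-s)$ for $0\le s<1$. Put $\phi(t)=\psi((|t|-\lambda+1)_+)$ for $|t|<\lambda$, and $\phi(t)=\infty$ otherwise. Then $\phi$ is even and convex, $e^{-\phi}$ is $C^2$ on $\bb R$, and $\phi''$ is nondecreasing on $[0,\lambda)$. Let $x$ have density proportional to $e^{-W}$, where
$$W(x)=\tfrac12|x|^2+\sum_i\phi(\inp{x}{f_i}).$$

The function $|x|^2-\inp{x}{f_i}^2$ is convex. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem; see \cite{BL}). Hence the density of $\inp{x}{f_i}$ is $e^{-t^2/2-\phi(t)}$ times an even log-concave function. That factor is nonincreasing in $|t|$, so Chebyshev's inequality for oppositely ordered functions gives
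$$\bb E\,\phi''(\inp{x}{f_i})\le\frac{\int\phi''(t)e^{-t^2/2-\phi(t)}\,dt}{\int e^{-t^2/2-\phi(t)}\,dt}\le Ce^{-(\lambda-1)^2/2}.$$
Choose $\lambda\le C\sqrt{\log2B}$ so that this is at most $1/B$.

For a unit vector $v$, the Bessel bound now yields $\bb E\,\partial_v^2W\le2$. Integration by parts gives $\bb E[\inp xv\,\partial_vW]=1$ and $\bb E(\partial_vW)^2=\bb E\,\partial_v^2W$. By Cauchy--Schwarz, $\sigma^2:=\bb E\inp xv^2\ge1/2$. (This is the Cram\'er--Rao inequality.)

Since $W-|x|^2/2$ is convex, the Brascamp--Lieb inequality \cite{BL} gives $\operatorname{Var}F(x)\le\bb E|\nabla F(x)|^2$. As $x$ is symmetric, it follows that
$$\sigma^2\le1,\qquad \bb E\inp xv^4\le\sigma^4+4\sigma^2\le9\sigma^4,\qquad \operatorname{Var}|x|^2\le4p.$$
By the Paley--Zygmund inequality, $\inp xv^2\ge1/4$ with probability at least $1/36$. Since $p/2\le\bb E|x|^2\le p$, the event $p/4\le|x|^2\le2p$ fails with probability at most $64/p\le1/72$. Let $u$ be $x/|x|$ conditioned on this event. Then (ii) holds, and (i) follows from $|\inp{x}{f_i}|<\lambda$.
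\end{proof}

\section{Proof Of The Main Theorems}

\noindent{\bf Proof of Theorem \ref{cube}(i).}
Identify $E$ with $\bb R^n$ or $\bb C^n$, let $K$ be its unit ball, and put $s=n^{1/3}$. Maximize
$$\det\Big(\sum_{j=1}^nx_jx_j^*+Y\Big)$$
over $x_1,\dots,x_n\in K$ and $Y\in s\cdot\operatorname{conv}\{uu^*:u\in K\}$. The maximum exists and is positive. Let $X$ be the matrix with columns $x_j$. After a linear change of coordinates, a maximizer satisfies $XX^*+Y=I$. Choose $u\in K$ for which $\rho=|u|^2$ is largest.

Moving $Y$ towards $suu^*$ cannot increase the determinant, so $\tr Y\ge s\rho$. Neither can replacing $x_j$ by $u$, so
$$1\ge\det(I-x_jx_j^*+uu^*)=(1-|x_j|^2)(1+\rho)+|\inp{x_j}{u}|^2.$$
Thus $1-|x_j|^2\le1/\rho$ for each $j$. Summing, we get
$$s\rho\le\tr Y=\sum_j(1-|x_j|^2)\le n/\rho,$$
and hence $\rho\le n^{1/3}$.

If $|\inp vy|\le1$ for all $v\in K$, then $\inp{Yy}{y}\le s$. By duality,
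\begin{equation}\label{ell}
\|Y^{1/2}w\|_E\le\sqrt s\,|w|\qquad\text{for all } w.
\end{equation}
Take a polar decomposition $X=(I-Y)^{1/2}U$ with $U$ unitary. Then
$$U-X=Y^{1/2}\big(I+(I-Y)^{1/2}\big)^{-1}Y^{1/2}U.$$
The inverse in this formula is a contraction, and $|Y^{1/2}Ue_j|^2=1-|x_j|^2\le1/\rho$. So \eqref{ell} gives $\|Ue_j\|_E\le\kappa:=1+\sqrt{s/\rho}$.

The vectors $b_j=Ue_j/\kappa$ therefore lie in $K$. If $v=\sum a_jb_j\in K$, then
$$|a|=\kappa|v|\le\sqrt\rho+\sqrt s\le2n^{1/6}.$$
Hence $\|\sum a_jb_j\|_E\le\|a\|_1\le2n^{2/3}\|\sum a_jb_j\|_E$ for all $a$. This bounds $d(E,\ell_1^n)$. Applying it to $E^*$ bounds $d(E,\ell_\infty^n)$. \qed

\medskip
We turn to the lower bound. Let $n$ be large, and set
$$m=n^3,\qquad k=\lceil n^{2/3}L^2\rceil,\qquad \eta=(k/n)^2,\qquad r=\lfloor k/(6L)\rfloor.$$
Let $\Gamma$ be an $n\times m$ matrix of independent $N(0,1/n)$ variables, with columns $g_1,\dots,g_m$. The key step says that every basis in the absolutely convex hull of this frame has a large dual basis.

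\begin{thm}\label{step}
With probability tending to one, every $A\in\cl A$ for which $\Gamma A$ is invertible satisfies
$$\|(\Gamma A)^{-1}\|_{\HS}^2\ge c\,n^2/k.$$
\end{thm}

\begin{proof}
For $A\in\cl A$ and $H\subseteq\{1,\dots,m\}$ with $|H|\le k$, define the quadratic form
$$Q_{H,A}(v)=\min\big\{|b|^2+\eta^{-1}|z|^2:\ v-\Gamma Ab-z\in\operatorname{span}\{g_i:i\in H\}\big\}.$$
It is at most $\eta^{-1}|v|^2$, it decreases when $H$ grows, and it does not depend on the rows of $A$ indexed by $H$. The minimizing pair $(b,z)$ is linear in $v$. Since $Q_{\emptyset,A}(v)\le|(\Gamma A)^{-1}v|^2$, it suffices to show that $\tr Q_{\emptyset,A}\ge cn^2/k$ for all $A\in\cl A$.

\smallskip
{\em Step 1. For fixed $H$ and $A$, we have $\tr Q_{H,A}\ge cn^2/k$ with probability at least $1-Ce^{-ck^2}$.}

We may assume that the rows indexed by $H$ vanish. Put $X=\Gamma A$, and let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $A$. Then $XX^T=\sum_l\sigma_l^2\gamma_l\gamma_l^T$, where the $\gamma_l$ are independent $N(0,I/n)$ vectors, independent of $\{g_i:i\in H\}$. Since $\sum\sigma_l^2\le n$, we have $\sigma_l^2\le2$ for $l>n/2$.

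Let $p=\lceil n/2\rceil$. Condition on the $g_i$ with $i\in H$ and the $\gamma_l$ with $l\le n/2$. Choose a subspace $V_0$ of dimension $p-k$ orthogonal to all of them. The map $y\mapsto(\inp{y}{\gamma_l})_{l>n/2}$ on $V_0$ is a $p\times(p-k)$ Gaussian matrix. Complete it to a square Gaussian matrix and apply Theorem \ref{sz} with $j=2k$. Intersecting the resulting $2k$-dimensional subspace with $V_0$, we obtain, with the stated probability, a subspace $F\subseteq V_0$ of dimension $k$ on which $|X^Ty|^2\le C\eta|y|^2$.

For a unit vector $y\in F$ with minimizing pair $(b,z)$,
$$1=\inp{b}{X^Ty}+\inp zy\le Q_{H,A}(y)^{1/2}\big(|X^Ty|^2+\eta\big)^{1/2}.$$
So $Q_{H,A}(y)\ge c/\eta$, and $\tr Q_{H,A}\ge ck/\eta=cn^2/k$.

\smallskip
{\em Step 2. Fix $H$, $A$, a set $J$ of $r$ indices and $\tau>0$. With probability at least $1-e^{-\tau}$, the form $Q=Q_{H,A}$ satisfies}
\begin{equation}\label{top}
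\sum_{i\in J}Q(g_i)\le\frac{2r}{n}\Big(\tr Q+\frac r\eta\Big)+\frac{4\tau}{n\eta}.
\end{equation}

Only the indices in $J'=J\setminus H$ contribute. Define $Q_0$ in the same way as $Q$, with the extra restriction that $(Ab)_i=0$ for $i\in J'$. Then $Q_0$ is independent of $\{g_i:i\in J'\}$, and $Q\le Q_0\le\eta^{-1}|\cdot|^2$. The two forms agree wherever the minimizer for $Q$ obeys the restriction, and this is a subspace of codimension at most $r$. Thus $Q_0-Q$ has rank at most $r$, and $\tr Q_0\le\tr Q+r/\eta$.

Given $Q_0$, the sum $\sum_{i\in J'}Q_0(g_i)$ is distributed as $\sum\lambda_\alpha Z_\alpha^2$. Here the $Z_\alpha$ are independent standard Gaussians, $0\le\lambda_\alpha\le1/(n\eta)$, and $\sum\lambda_\alpha\le(r/n)\tr Q_0$. Since $\bb Ee^{tZ_\alpha^2}\le e^{2t}$ for $0\le t\le1/4$, the exponential Markov inequality with parameter $n\eta/4$ gives \eqref{top}.

\smallskip
{\em Step 3. With probability tending to one, the following hold for all $A\in\cl A$ and all $H$ with $|H|\le k$, where $Q=Q_{H,A}$.}
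\begin{itemize}
\item[(a)] {\em If $N(A)\le k^2/L^2$, then $\tr Q\ge cn^2/k$.}
\item[(b)] {\em If $N(A)\ge n$, then all but at most $r$ indices $i$ satisfy}
\begin{equation}\label{beta}
Q(g_i)\le\beta:=\frac Cn\Big(\tr Q+\frac r\eta+\frac{N(A)L}{r\eta}\Big).
\end{equation}
\end{itemize}

Call $A\in\cl A$ a grid matrix if its entries are multiples of $n^{-5}$. For an integer $N\ge n$, the number of triples $(H,J,A)$ in which $A$ is a grid matrix with $N(A)\le N$ is at most
$$(m+1)^{2k}(1+2n^9)^N\le e^{18NL}.$$
Take a union bound in Step 1 with $N=\lfloor k^2/L^2\rfloor$. Take another in Step 2, with $\tau=20NL$, and sum over $N\ge n$. Both failure probabilities tend to zero. We may also assume that $|g_i|\le2$ for all $i$.

Given $A$, round its entries towards zero to get a grid matrix $A^\circ$. Then $N(A^\circ)\le N(A)$ and $\|\Gamma A-\Gamma A^\circ\|\le2n^{-3/2}\le\sqrt\eta$. Absorbing the difference into $z$ shows that each of $Q_{H,A}$ and $Q_{H,A^\circ}$ is at most three times the other. This gives (a). For (b), apply \eqref{top} to $A^\circ$ with $N=N(A)$, taking for $J$ the indices of the $r$ largest values of $Q_{H,A^\circ}(g_i)$.

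\smallskip
{\em Step 4. Iteration.}

Fix $\Gamma$ as in Step 3. Start with $H=\emptyset$ and any $A\in\cl A$. We may assume that $T:=\tr Q_{\emptyset,A}\le n^2/k$. As long as $N(A)>k^2/L^2$, perform the following round.

Add to $H$ the exceptional indices in (b). The form decreases, and now $Q_{H,A}(g_i)\le\beta$ for every $i$, where $\beta$ is the value in \eqref{beta} before the enlargement. Let $\pi$ be the orthogonal projection onto $V=\{g_i:i\in H\}^\perp$, and put $u_i=\pi g_i$. In the notation of Proposition \ref{round}, $Q_{H,A}(v)=|P_0\pi v|^2$, where $P_0$ is the least-norm right inverse of $M_A$. That proposition gives $A'\in\cl A$ with
$$\tr Q_{H,A'}\le(1+3/L)\tr Q_{H,A},\qquad N(A')\le CnL(1+\beta L^2).$$
Replace $A$ by $A'$.

During the first $\lfloor6L\rfloor$ rounds we have $|H|\le k$, and the trace stays below $e^{18}T$. Note that $r/\eta\le n^2/k\le n^{4/3}/L^2$ and $r\eta\ge L^5/7$. Since $N(A)>n^{4/3}L^2$ at the start of a round, each of these rounds gives
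$$N(A')\le C\Big(n^{4/3}L+\frac{N(A)}{L}\Big)\le\frac{N(A)}2$$
for large $n$. Initially $N(A)\le n^4$, so the process stops within $\lfloor6L\rfloor$ rounds. At that point (a) applies, and $cn^2/k\le e^{18}T$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cube}(ii).}
By adjusting $c$ we may assume that $n$ is large. Symmetrization and the contraction principle give
$$\bb E\sup_{|y|=1}\Big|\frac1m\sum_i|\inp{g_i}{y}|-\sqrt{\frac{2}{\pi n}}\Big|\le4\,\bb E\Big|\frac1m\sum_ig_i\Big|\le\frac4{\sqrt m}.$$
So we can fix $\Gamma$ satisfying the conclusion of Theorem \ref{step} and also
\begin{equation}\label{avg}
\frac1m\sum_i|\inp{g_i}{y}|\ge\frac{|y|}{2\sqrt n}\qquad\text{for all } y.
\end{equation}
Let $E$ have as its unit ball $K$ the absolutely convex hull of the $g_i$, and put $d=d(E,\ell_1^n)$.

There is a basis $x_1,\dots,x_n\in K$ whose dual basis $y_1,\dots,y_n$ satisfies $\sum_j|\inp{g_i}{y_j}|\le d$ for all $i$. By \eqref{avg}, $\sum_j|y_j|\le2d\sqrt n$. Order the basis so that $|y_j|$ is nonincreasing. Then $j|y_j|\le2d\sqrt n$ for every $j$.

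With $S=1+\lceil\log_2n\rceil$ and $h_j$ as in Proposition \ref{haar}, put
$$x'_l=\frac1{2S}\sum_j\sqrt{n/j}\;h_j(l)\,x_j.$$
The sum has at most $S$ nonzero coefficients, each of modulus at most $2$, so $x_l'\in K$. Hence the matrix with columns $x'_l$ is $\Gamma A$ for some $A\in\cl A$. The Haar matrix is orthogonal, so $\Gamma A$ is invertible and
$$\frac{cn^2}{k}\le\|(\Gamma A)^{-1}\|_{\HS}^2=4S^2\sum_j\frac jn|y_j|^2\le16S^2d^2.$$
Therefore $d\ge cn/(S\sqrt k)\ge cn^{2/3}/L^2$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{flat}.}
We have $\sum|f_i|^2\le Bn$. Vectors of norm at most $n^{-1/2}$ impose no condition, so we may assume that the sequence is finite. Put
$$q=\lceil\log(Bn)\rceil+5000,\qquad\alpha=1/5000,\qquad\delta_j=e\,(j/n)^\alpha.$$
If $n\le q$, then $n\le C\log2B$ and any orthonormal basis will do. So let $n>q$.

Starting from $\cl H_n=\cl H$, we choose unit vectors $u_j\in\cl H_j$ for $j=n,n-1,\dots,q+1$, and set $\cl H_{j-1}=\cl H_j\cap u_j^\perp$. Writing $P_j$ for the orthogonal projection onto $\cl H_j$, we maintain
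\begin{equation}\label{pot}
\Phi_j:=\sum_i|P_jf_i|^{2q}\le\delta_j^q.
\end{equation}
This holds for $j=n$, because $\Phi_n\le Bn\le e^q$.

Suppose that it holds for some $j>q$. The vectors $\delta_j^{-1/2}P_jf_i$ lie in the unit ball of $\cl H_j$ and have Bessel bound $Bn/j$. Draw $u_j$ as in Proposition \ref{gibbs}. By part (i),
\begin{equation}\label{uj}
\sqrt j\,|\inp{u_j}{f_i}|\le C(j/n)^{\alpha/2}\sqrt{\log(2Bn/j)}\qquad\text{for all } i.
\end{equation}
Since $|P_{j-1}f_i|^2=|P_jf_i|^2-|\inp{u_j}{P_jf_i}|^2$ and $q<j$, part (ii) gives
$$\bb E\Phi_{j-1}\le\Big(\frac{71}{72}+\frac1{72}\Big(1-\frac1{16j}\Big)^q\Big)\Phi_j\le\Big(1-\frac{q}{2304j}\Big)\Phi_j\le\Big(1-\frac1j\Big)^{\alpha q}\Phi_j.$$
So some outcome satisfies \eqref{uj} together with \eqref{pot} for $j-1$.

Finally, let $u_1,\dots,u_q$ be any orthonormal basis of $\cl H_q$. By \eqref{pot}, $|\inp{u_j}{f_i}|\le\sqrt{\delta_q}$ for $j\le q$.

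The vectors $w_l=\sum_jh_j(l)u_j$ form an orthonormal basis of $\cl H$. By Proposition \ref{haar}, each dyadic range of $j$ contributes at most one term to $w_l$. Hence
$$\sqrt n\,|\inp{w_l}{f_i}|\le C\sqrt{q\delta_q}+C\sum_{1\le2^s<2n}(2^s/n)^{\alpha/2}\sqrt{\log(4Bn/2^s)}.$$
The sum is at most $C\sqrt{\log2B}$. If $B\ge n$, then $q\delta_q\le eq\le C\log2B$. If $B<n$, then $q\le2\log n+5001$, and $q\delta_q=eq^{1+\alpha}n^{-\alpha}\le C$. This completes the proof. \qed

\section{Consequences For Kernel Functions}\label{cons}

Theorem \ref{flat} applies whenever the supremum norm on a reproducing kernel Hilbert space can be read off from a Bessel sequence of kernel functions. We begin with the ball, using the normalized measure on the unit sphere of $\bb C^\nu$.

\begin{thm}\label{ball}
For all $\nu\ge2$ and $m\ge0$, the homogeneous polynomials of degree $m$ on $\bb C^\nu$ have an orthonormal basis bounded on the sphere by $C\sqrt{\nu\log\nu}$. Hence the Hardy space of the ball has a uniformly bounded orthonormal basis of homogeneous polynomials.
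\end{thm}

\begin{proof}
Let $m\ge1$, and let $n$ be the dimension of the space. Its reproducing kernel is $n\inp zw^m$. So for $z,w$ on the sphere,
$$f(w)=\sqrt n\,\inp{f}{\widetilde k_w},\qquad|\inp{\widetilde k_z}{\widetilde k_w}|=\cos^m\theta(z,w),$$
where $\theta(z,w)=\arccos|\inp zw|$ is the usual metric on projective space. Let $\Lambda$ be a maximal $\epsilon$-separated set for $\theta$, with $\epsilon=1/(10\sqrt m)$.

Suppose that $\|f\|_\infty=|f(z)|=1$. Up to a unimodular factor, some $w\in\Lambda$ equals $\cos\theta\,(z+v\tan\theta)$, where $\theta\le\epsilon$ and $v\perp z$ is a unit vector. On the disk $|t|\le m^{-1/2}$ we have $|f(z+tv)|\le(1+|t|^2)^{m/2}\le\sqrt e$. By Schwarz's lemma,
$$|f(w)|\ge\big(1-(1+\sqrt e)\sqrt m\tan\epsilon\big)\cos^m\epsilon\ge1/2.$$
Thus $\|f\|_\infty\le2\sqrt n\max_{w\in\Lambda}|\inp{f}{\widetilde k_w}|$ for every $f$ in the space.

A projective ball of radius $\theta\le\pi/2$ has measure $\sin^{2\nu-2}\theta$. So for each integer $a\ge1$, a ball of radius $a\epsilon$ contains at most $(2a+1)^{2\nu}$ points of $\Lambda$. Since $\cos^m\theta\le e^{-m\theta^2/2}$, Schur's test on the Grammian shows that $\{\widetilde k_w\}_{w\in\Lambda}$ has Bessel bound
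$$\sum_{a\ge1}(2a+1)^{2\nu}e^{-(a-1)^2/200}\le(C\nu)^\nu.$$
Now apply Theorem \ref{flat}. The last assertion follows because different degrees are orthogonal.
\end{proof}

\begin{remark}
Every linear function of norm one has supremum $\sqrt\nu$. So the bound in Theorem \ref{ball} is optimal in $\nu$ up to the factor $\sqrt{\log\nu}$.
\end{remark}

\begin{thm}\label{bundle}
Let $\cl L$ be a positive Hermitian holomorphic line bundle on a compact complex manifold $M$ with a fixed smooth volume form. The spaces $H^0(M,\cl L^m)$, $m\ge1$, have orthonormal bases whose pointwise norms are bounded independently of $m$.
\end{thm}

\begin{proof}
Here constants may depend on $M$, $\cl L$ and the volume form. It suffices to treat large $m$. Let $\nu=\dim M$ and fix a Riemannian metric. Around each point choose holomorphic coordinates and a holomorphic frame in which the metric of $\cl L$ is $e^{-\varphi}$ with $|\varphi(z)|\le C|z|^2$. By compactness this can be done uniformly.

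A section $s$ of $\cl L^m$ then has $|s|^2=|f|^2e^{-m\varphi}$ with $f$ holomorphic, and $m\varphi$ is bounded on $|z|\le m^{-1/2}$. Schwarz's lemma at a maximum point of $|s|$ gives an $\epsilon>0$, independent of $m$, such that $\|s\|_\infty\le2\max_\Lambda|s|$ for any maximal $\epsilon m^{-1/2}$-separated set $\Lambda$. The mean value inequality gives
$$|s(x)|^2\le Cm^\nu\int_{B(x,Cm^{-1/2})}|s|^2.$$
For $x\in\Lambda$ these balls have bounded overlap, so $\sum_{x\in\Lambda}|s(x)|^2\le C_1m^\nu\|s\|_{L^2}^2$.

Hence the kernel sections at the points of $\Lambda$, divided by $(C_1m^\nu)^{1/2}$, have Bessel bound one. In particular they have norm at most one. Theorem \ref{flat} gives an orthonormal basis bounded by $C(m^\nu/n)^{1/2}$, where $n=\dim H^0(M,\cl L^m)$. By the Riemann--Roch and Kodaira vanishing theorems, $n\ge cm^\nu$.
\end{proof}

\begin{ex}
Let $F\subseteq\cl H$ have dimension $r$, and let $\{f_i\}$ be a $1/2$-net of its unit sphere with at most $25^r$ elements. It has Bessel bound $B=25^r$. Every orthonormal basis of $\cl H$ has an element $w$ whose projection onto $F$ has norm at least $\sqrt{r/n}$, and then $\max_i|\inp{w}{f_i}|\ge\frac12\sqrt{r/n}$. So the factor $\sqrt{\log2B}$ in Theorem \ref{flat} is needed throughout the range $B\le25^n$.
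\end{ex}

\begin{remark}
Theorem \ref{cube}(i) is also a statement about kernel functions. In a reproducing kernel Hilbert space of dimension $n$, apply it to the closed absolutely convex hull of the normalized kernel functions. This gives exactly $n$ vectors $b_j$ in that hull such that
$$|f(x)|^2\le4n^{1/3}\,|k_x|^2\sum_{j=1}^n|\inp{f}{b_j}|^2\qquad\text{for all } f \text{ and } x.$$
\end{remark}

We end by listing what has been proved and what is left.

\begin{itemize}
\item The largest distance from a real $n$-dimensional normed space to the cube is $n^{2/3+o(1)}$ (Theorem \ref{cube}). The factor $\log^2n$ between our two bounds remains.
\item A Bessel sequence of unit vectors in finite dimension is flat in some orthonormal basis, with the optimal dependence on the Bessel bound (Theorem \ref{flat}).
\item Both parts of Problem \ref{p2} have an affirmative answer in every dimension (Theorems \ref{ball} and \ref{bundle}). Unlike Bourgain's bases, ours are not explicit.
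\end{itemize}

\begin{thebibliography}{99}
\bibitem{Bo1} J. Bourgain, {\em Applications of the spaces of homogeneous polynomials to some problems on the ball algebra}, Proc. Amer. Math. Soc. 93 (1985).
\bibitem{Bo2} J. Bourgain, {\em On uniformly bounded bases in spaces of holomorphic functions}, Amer. J. Math. 138 (2016).
\bibitem{BS} J. Bourgain and S. J. Szarek, {\em The Banach--Mazur distance to the cube and the Dvoretzky--Rogers factorization}, Israel J. Math. 62 (1988).
\bibitem{BT} J. Bourgain and L. Tzafriri, {\em Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. 57 (1987).
\bibitem{BV} M. Bownik and J. T. van Velthoven, {\em Riesz sequences near the critical density}, arXiv:2609.21589.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, {\em On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).
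\bibitem{CCLV} P. G. Casazza, O. Christensen, A. Lindner and R. Vershynin, {\em Frames and the Feichtinger conjecture}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{Gi} A. A. Giannopoulos, {\em A note on the Banach--Mazur distance to the cube}, Oper. Theory Adv. Appl. 77 (1995).
\bibitem{Gl} E. D. Gluskin, {\em The diameter of the Minkowski compactum is roughly equal to $n$}, Funct. Anal. Appl. 15 (1981).
\bibitem{KW} J. Kiefer and J. Wolfowitz, {\em The equivalence of two extremum problems}, Canad. J. Math. 12 (1960).
\bibitem{LP} S. Lata and V. I. Paulsen, {\em The Feichtinger conjecture and reproducing kernel Hilbert spaces}, Indiana Univ. Math. J. 60 (2011).
\bibitem{MSTX} V. Madan, M. Singh, U. Tantipongpipat and W. Xie, {\em Combinatorial algorithms for optimal design}, COLT 2019.
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, {\em Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).
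\bibitem{MO} J. Marzo and J. Ortega-Cerd\`a, {\em Uniformly bounded orthonormal polynomials on the sphere}, Bull. London Math. Soc. 47 (2015).
\bibitem{OC} J. Ortega-Cerd\`a, {\em There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.
\bibitem{OP} R. I. Ovsepian and A. Pe\l czy\'nski, {\em On the existence of a fundamental total and bounded biorthogonal sequence in every separable Banach space, and related constructions of uniformly bounded orthonormal systems in $L^2$}, Studia Math. 54 (1975).
\bibitem{Pe} A. Pe\l czy\'nski, {\em Structural theory of Banach spaces and its interplay with analysis and probability}, Proc. Int. Congress Math., Warsaw, 1983.
\bibitem{RW} J. Ryll and P. Wojtaszczyk, {\em On homogeneous polynomials on a complex ball}, Trans. Amer. Math. Soc. 276 (1983).
\bibitem{Sh} B. Shiffman, {\em Uniformly bounded orthonormal sections of positive line bundles on complex manifolds}, Contemp. Math. 644 (2015).
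\bibitem{Sz1} S. J. Szarek, {\em Spaces with large distance to $\ell_\infty^n$ and random matrices}, Amer. J. Math. 112 (1990).
\bibitem{Sz2} S. J. Szarek, {\em Condition numbers of random matrices}, J. Complexity 7 (1991).
\bibitem{ST} S. J. Szarek and M. Talagrand, {\em An ``isomorphic'' version of the Sauer--Shelah lemma and the Banach--Mazur distance to the cube}, Lecture Notes in Math. 1376 (1989).
\bibitem{Ti} K. Tikhomirov, {\em On the Banach--Mazur distance to the cross-polytope}, Adv. Math. 345 (2019).
\bibitem{Yo} P. Youssef, {\em Restricted invertibility and the Banach--Mazur distance to the cube}, Mathematika 60 (2014).
\end{thebibliography}

\end{document}
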